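\documentclass[12pt]{article}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{times}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\mathop{\mathrm{div}}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}

\title{Increasing stability toward the boundary\\ in the Calder\'on problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The recovery of a conductivity from its Dirichlet-to-Neumann map is
Lipschitz stable on the boundary and logarithmically stable in the
interior. We determine how one regime passes into the other, for the
nonlinear problem in a Lipschitz domain of dimension $n\ge2$. For
conductivities bounded in $W^{s,\infty}$, $s\ge5n+3$, and a data error
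$\eps$, the largest possible error at a point of depth $d$ is comparable
to $\eps+\bigl(d/\log(2+d^{s}/\eps)\bigr)^{s}$.
\end{abstract}

\section{Introduction}

Electrical impedance tomography resolves features near the surface of a
body better than deep ones. The known stability theorems describe the two
extreme situations. Boundary values of the conductivity depend on the
data in a Lipschitz way, and its boundary derivatives in a H\"older way
\cite{SU88,A90}. In the interior the dependence is logarithmic
\cite{A88}, and this cannot be improved \cite{Ma}. Neither result says how
the stability varies with the depth. Taylor expansion from the boundary
gives a bound that does not tend to zero with the data error, while the
interior estimate is the same at all points.

The role of depth has been studied in special models. Dobson \cite{Do}
estimated the resolution of the linearized problem. Nagayasu, Uhlmann and
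Wang \cite{NUW09} proved an optimal depth-dependent estimate for the
linearized problem of finding an inclusion. Depth-dependent bounds on the
distinguishability of a circular or spherical inclusion in a homogeneous
ball are given in \cite{AS,GK,GH}. To our knowledge, the question has
remained open for general conductivities. Here we answer it, with matching
upper and lower bounds.

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded connected Lipschitz domain,
and let $d(x)=\mathrm{dist}(x,\partial\Omega)$. For $M\ge2$ and an integer
$s$, let $\Gamma$ be the set of real functions $\gamma$ with
$\gamma\ge1/M$ and
$\|\gamma\|_{W^{s,\infty}(\Omega)}
=\max_{|\alpha|\le s}\|\partial^\alpha\gamma\|_{L^\infty(\Omega)}\le M$.
We consider the equation
\begin{equation}\label{eq}
\dv(\gamma\nabla u)=0\quad\text{in }\Omega .
\end{equation}
Its Dirichlet-to-Neumann map (DN map)
$\Lambda:H^{1/2}(\partial\Omega)\to H^{-1/2}(\partial\Omega)$ sends the
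trace of a solution $u$ to its conormal derivative. We write
$\|\cdot\|_*$ for the operator norm, and $\Lambda_l$ for the DN map of
$\gamma_l$.

\begin{theorem}\label{thm}
Let $s\ge5n+3$. There is a constant $C$, depending only on $n,s,M$ and
$\Omega$, such that
\begin{equation}\label{main}
|\gamma_1(x)-\gamma_2(x)|
\le C\exp\Bigl(\frac{C\,d(x)}{h}\Bigr)\|\Lambda_1-\Lambda_2\|_*
+C h^{s}\|\gamma_1-\gamma_2\|_{W^{s,\infty}(\Omega)}
\end{equation}
for all $\gamma_1,\gamma_2\in\Gamma$, all $x\in\overline\Omega$ and all
$h>0$.
\end{theorem}

The best choice of $h$ gives the exact modulus of continuity at each
point. Put
\[
\mathcal E(x,\eps)=\sup\bigl\{|\gamma_1(x)-\gamma_2(x)|:\
\gamma_1,\gamma_2\in\Gamma,\ \|\Lambda_1-\Lambda_2\|_*\le\eps\bigr\}.
\]

\begin{theorem}\label{thm2}
Let $s\ge5n+3$. For $x\in\overline\Omega$ and $0<\eps\le1$,
\begin{equation}\label{modulus}
\mathcal E(x,\eps)\asymp\eps+
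\left(\frac{d(x)}{\log\bigl(2+d(x)^s/\eps\bigr)}\right)^{s},
\end{equation}
where the two implied constants depend only on $n,s,M$ and $\Omega$.
\end{theorem}

\begin{remark}\rm
\smallskip\noindent 1. Lipschitz stability holds throughout the layer
$d(x)\le\eps^{1/s}$. If $d(x)\ge\eps^{a}$ with a fixed $a<1/s$, and $\eps$
is small, the error is of order $(d(x)/\log(1/\eps))^s$. Thus the length
resolved at depth $d$ is $d/\log(1/\eps)$.

\medskip\noindent 2. Taking the supremum in $x$ shows that the global
modulus of continuity in $L^\infty(\Omega)$ is exactly
$(\log(1/\eps))^{-s}$ as $\eps\to0$. For comparison, Novikov \cite{No}
($n=3$) and Santacesaria \cite{Sa} ($n=2$) obtained the exponent $m-n$
for potentials in $W^{m,1}$, and the examples of \cite{Ma} exclude
exponents larger than $m(2n-1)/n$ for potentials in $C^m$. For recent
estimates of low Fourier modes of a potential, see \cite{LTS}.

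\medskip\noindent 3. The conductivities need not be close to a constant or
agree near $\partial\Omega$. The bound $s\ge5n+3$ is not meant to be
optimal. The constant in \eqref{main} is not explicit, since one step uses
compactness and the known uniqueness theorems.
\end{remark}

The main idea comes from the work of Nagayasu, Uhlmann and Wang
\cite{NUW13} on increasing stability for the acoustic equation at high
frequency. They treat low, intermediate and high Fourier modes separately,
bound the error made by the complex geometrical optics (CGO) solutions by
a small multiple of the unknown difference, and absorb it. We carry this
out at all distances from a boundary point at once, so that $1/d(x)$ takes
the place of the frequency. For this we need CGO solutions that oscillate
at depth $d$, decay to high order away from that region, and obey bounds
independent of $d$. We build them after an inversion. Inversions and
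spherical phases were used for related purposes in \cite{GH,IINSU}. The
passage to a supremum over scales is modelled on Simon's proof of the
Schauder estimates \cite{Si}.

\section{Complex geometrical optics solutions}

Unless stated otherwise, $C$ depends only on $n,s,M$ and $\Omega$. Let
$D=\mathrm{diam}\,\Omega$. As $\Omega$ is Lipschitz, there is
$\kappa\in(0,1)$ such that each of the following sets contains a ball of
radius $\kappa t$:
\begin{equation}\label{cork}
B(p,t)\setminus\Omega\quad(p\in\partial\Omega,\ t>0),\qquad
B(x,t)\cap\Omega\quad(x\in\overline\Omega,\ 0<t\le D).
\end{equation}
We extend each $\gamma\in\Gamma$ to $\R^n$ so that
$\|\log\gamma\|_{W^{s,\infty}}\le C$ and $\gamma=1$ outside a fixed ball.
Put $q=\Delta\sqrt\gamma/\sqrt\gamma$.

Fix $p\in\partial\Omega$ and $0<d\le D$, and choose $x_0$ with
$B(x_0,\kappa d)\subset B(p,d)\setminus\Omega$. We use the variable
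\[
y=d\,\frac{x-x_0}{|x-x_0|^2},\qquad x=x(y)=x_0+d\,\frac{y}{|y|^2}.
\]
The image $U$ of $\Omega$ lies in $\{d/(2D)\le|y|\le1/\kappa\}$. The part
of $\Omega$ far from $p$ is sent close to $y=0$.

The inversion is conformal. Hence \eqref{eq} becomes
$\dv(\sigma\nabla u)=0$ in $U$, with $\sigma=|y|^{4-2n}\gamma(x(y))$.
Put $v=\sqrt\sigma\,u$, $A=\nabla\log\sqrt\sigma$ and
$\nabla_Av=\nabla v-Av=\sqrt\sigma\,\nabla u$. The equation is then
\begin{equation}\label{eqv}
(\Delta-V)v=0,\qquad
V=\Delta\sqrt\sigma/\sqrt\sigma=d^2|y|^{-4}q(x(y)).
\end{equation}
Let $A_0=(2-n)y/|y|^2$. Both $V$ and $A-A_0$ vanish for $|y|\le d/C$, and
the chain rule gives, for $|\alpha|\le s-2$,
\begin{equation}\label{coef}
\begin{gathered}
|\partial^\alpha V|\le Cd^2|y|^{-4-|\alpha|},\qquad |V|\le C|y|^{-2},\\
|A-A_0|\le Cd|y|^{-2},\qquad |A|\le C|y|^{-1}.
\end{gathered}
\end{equation}

Let $U^*=\bigcup_{y\in U}B(y,c|y|)$. If $c\in(0,1/2)$ is small and $K>2$
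is large, depending on $\kappa$, then for every $\rho>0$
\begin{equation}\label{hole}
\begin{gathered}
\mathcal A_\rho=\{\rho/K<|y|<K\rho\}\ \text{contains a ball of radius }
\rho/K\\ \text{that is disjoint from }U^*.
\end{gathered}
\end{equation}
For $\rho>1$ this holds because $U^*\subset B(0,2/\kappa)$. For
$\rho\le1$ take $t=d/\rho$ in \eqref{cork}. The ball outside $\Omega$
contains a ball of radius $\kappa t/4$ on which
$\kappa t/2\le|x-x_0|\le2t$. Its image misses $U$, has radius comparable
to $\rho$, and lies where $|y|$ is comparable to $\rho$. Shrinking the
image gives \eqref{hole}.

The potential $V$ is of critical size near $|y|=d$. Property \eqref{hole}
allows us to prove a Carleman estimate that is nevertheless uniform in
$d$.

\begin{lemma}\label{carl}
Let $k\ge1$, $\tau>0$, and let $\nu\in\R^n$ be a unit vector. For
$v\in C_0^\infty(U^*)$,
\[
\bigl\||y|^{k-2}e^{\tau\nu\cdot y}v\bigr\|_{L^2}
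\le C_k\bigl\||y|^{k}e^{\tau\nu\cdot y}(\Delta-V)v\bigr\|_{L^2}.
\]
\end{lemma}

\begin{proof}
We use only \eqref{hole} and $|V|\le C|y|^{-2}$, which are invariant under
dilations and rotations. So we may take $\tau=1$, $\nu\cdot y=y_1$, and
$v$ real. Write $r=|y|$, $\hat y=y/r$ and $\|\cdot\|=\|\cdot\|_{L^2}$.
Constants may depend on $k$.

We first show that, if $R$ is large, every $v\in C_0^\infty(\{r>R\})$
satisfies
\begin{equation}\label{outer}
\|r^{k-2}e^{y_1}v\|\le C\|r^ke^{y_1}(\Delta-V)v\|.
\end{equation}
Put $\varphi=y_1+k\log r+1/r$, $X=\nabla\varphi$ and $w=e^\varphi v$. Then
$|X|=1+O(1/r)$ and $e^\varphi\Delta v=Pw+Qw$, where $P=\Delta+|X|^2$ and
$Q=-2X\cdot\nabla-\Delta\varphi$. Integration by parts gives
\[
2(Pw,Qw)=\int4\varphi''(\nabla w,\nabla w)+4\varphi''(X,X)w^2
-(\Delta^2\varphi)w^2 .
\]
Here $\varphi''=\lambda_1I-\lambda_2\,\hat y\otimes\hat y$ with
$\lambda_1=kr^{-2}-r^{-3}$ and $\lambda_2=2kr^{-2}-3r^{-3}\ge0$. Let
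$t=\hat y\cdot X/|X|$ and $\eta=\lambda_1-\lambda_2(1-t^2)$. Splitting
$\hat y$ into its parts parallel and orthogonal to $X$, we find
\[
\begin{gathered}
\varphi''(\nabla w,\nabla w)\ge\eta|\nabla w|^2
-Cr^{-2}|\nabla w|\,|X\cdot\nabla w|,\\
\eta|X|^2+\varphi''(X,X)=(2\lambda_1-\lambda_2)|X|^2=r^{-3}|X|^2 .
\end{gathered}
\]
For any smooth function $f$,
\begin{equation}\label{ibp}
\int f|\nabla w|^2=\int\bigl(f|X|^2+\tfrac12\Delta f\bigr)w^2-\int fw\,Pw .
\end{equation}
We apply this with $f=\eta$. We have $\eta,\Delta\varphi=O(r^{-2})$ and
$\Delta\eta,\Delta^2\varphi=O(r^{-4})$, and
$|X\cdot\nabla w|\le|Qw|+Cr^{-2}|w|$. Therefore
\begin{align*}
2(Pw,Qw)\ge{}&4\int r^{-3}|X|^2w^2
-C\|r^{-2}w\|\bigl(\|r^{-2}w\|+\|Pw\|\bigr)\\
&-C\|r^{-2}\nabla w\|\bigl(\|Qw\|+\|r^{-2}w\|\bigr).
\end{align*}
By \eqref{ibp} with $f=r^{-4}$,
$\|r^{-2}\nabla w\|\le C\|r^{-2}w\|+CR^{-2}\|Pw\|$. Adding
$\|Pw\|^2+\|Qw\|^2$, we obtain for large $R$
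\[
\|e^\varphi\Delta v\|^2\ge3\|r^{-3/2}w\|^2-C\|r^{-2}w\|^2
\ge(3R-C)\|r^{-2}w\|^2 .
\]
Since $\|Vw\|\le C\|r^{-2}w\|$, this gives \eqref{outer}. We now fix $R$.

Next let $\mathcal A'_\rho=\{\rho/2<r<\rho\}$. For each $\delta>0$ there
is $C_\delta$ such that, for $v\in C_0^\infty(U^*)$ and $\rho>0$,
\begin{equation}\label{inner}
\|v\|_{L^2(\mathcal A'_\rho)}+\rho\|\nabla v\|_{L^2(\mathcal A'_\rho)}
\le\delta\|v\|_{L^2(\mathcal A_\rho)}
+C_\delta\rho^2\|(\Delta-V)v\|_{L^2(\mathcal A_\rho)} .
\end{equation}
Otherwise, after scaling to $\rho=1$, there are functions $v_i$ and
uniformly bounded potentials $V_i$ on $\mathcal A_1$ for which the left
side equals $1$, $\|v_i\|_{L^2(\mathcal A_1)}\le1/\delta$, and
$(\Delta-V_i)v_i\to0$ in $L^2(\mathcal A_1)$. Each $v_i$ vanishes on a
ball of radius $1/K$ in $\mathcal A_1$. By interior estimates a
subsequence converges in $H^1_{\rm loc}(\mathcal A_1)$. The limit is
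nonzero, vanishes on a ball and satisfies $|\Delta v|\le C|v|$. This
contradicts unique continuation.

Finally, let $v\in C_0^\infty(U^*)$. Applying \eqref{outer} to $v$ times
a cutoff gives
\[
\|r^{k-2}e^{y_1}v\|_{L^2(r>2R)}\le C\|r^ke^{y_1}(\Delta-V)v\|
+C\|v\|_{H^1(R<r<2R)} .
\]
Multiply \eqref{inner} by $\rho^{k-2}$, square, and sum over
$\rho=2^{1-j}R$, $j\ge0$. As $e^{y_1}$ is bounded above and below for
$r<2KR$, we get
\begin{multline*}
\|r^{k-2}e^{y_1}v\|_{L^2(r<2R)}+\|v\|_{H^1(R<r<2R)}\\
\le C\delta\|r^{k-2}e^{y_1}v\|+C_\delta\|r^ke^{y_1}(\Delta-V)v\| .
\end{multline*}
The lemma follows from the last two inequalities when $\delta$ is small.
\end{proof}

\begin{lemma}\label{solve}
Let $k\ge1$, $\tau\ge1$, and suppose $|F|\le|y|^ke^{\tau\nu\cdot y}$ in
$U^*$. Then $(\Delta-V)w=F$ has a solution in $U^*$ such that
\[
|w|+|\nabla w|\le C_k\,\tau^{n/2+1}|y|^{k-n/2-1}e^{\tau\nu\cdot y}
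\quad\text{in }U .
\]
\end{lemma}

\begin{proof}
Lemma~\ref{carl} and the Hahn--Banach theorem give a solution with
\[
\bigl\||y|^{-k}e^{-\tau\nu\cdot y}w\bigr\|_{L^2(U^*)}
\le C_k\bigl\||y|^{2-k}e^{-\tau\nu\cdot y}F\bigr\|_{L^2(U^*)}\le C_k .
\]
Let $y\in U$ and $\rho=c|y|/\tau$. On $B=B(y,\rho)\subset U^*$ the weights
are comparable to their values at $y$, and $\rho^2|V|\le C$. It remains to
use the interior estimate
\[
|w(y)|+\rho|\nabla w(y)|\le C\rho^{-n/2}\|w\|_{L^2(B)}
+C\rho^2\|F\|_{L^\infty(B)} .\qedhere
\]
\end{proof}

Let $\Theta$ be the compact manifold of vectors $\theta=\nu+i\nu'$ with
$\nu,\nu'\in\R^n$ orthonormal. For $\theta\in\Theta$ put
$z=\theta\cdot y$. Since $\theta\cdot\theta=0$, every holomorphic function
of $z$ is harmonic. Let $N_0=(2n+2)(s+2)+n$.

\begin{proposition}\label{cgo}
Let $N\ge N_0$ be an integer, $\theta\in\Theta$ and $\tau\ge1$. There is a
solution $v$ of \eqref{eqv} in $U^*$ such that, in $U$,
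\begin{equation}\label{expansion}
e^{-\tau z}\nabla_Av=\tau\theta z^N+\sum_{j=0}^{2n}\tau^{-j}c_j(y,\theta)
+\tau^{-n}\mathcal R(y,\theta,\tau),
\end{equation}
where $|\partial_\theta^\beta c_j|+|\mathcal R|\le C_N|y|^s$ for
$|\beta|\le n+2$. If $\tau=1$, then also
\begin{equation}\label{free}
|\nabla_Av-\nabla_{A_0}(z^Ne^z)|\le C_N\,d\,|y|^s\quad\text{in }U .
\end{equation}
\end{proposition}

\begin{proof}
For compactly supported $b$, the Cauchy transform
\[
\mathcal C_\theta b(y)=\frac1{2\pi}\int_{\R^2}
\frac{b(y-t_1\nu-t_2\nu')}{t_1+it_2}\,dt
\]
satisfies $\theta\cdot\nabla\mathcal C_\theta b=b$. On bounded sets it
preserves $W^{j,\infty}$ regularity jointly in $(y,\theta)$. Fix
$\chi\in C_0^\infty(\R^n)$ equal to $1$ on $B(0,2/\kappa)$, and let
$\ell=s+2$. By \eqref{coef}, $z^\ell V$ has norm at most $Cd^2$ in
$W^{s-2,\infty}$ on $\mathrm{supp}\,\chi\times\Theta$. For $L\ge\ell$,
\[
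(\Delta-V)(z^Lb)=z^{L-\ell}\,T_Lb,\qquad
T_Lb=z^\ell\Delta b+2Lz^{\ell-1}\theta\cdot\nabla b-z^\ell Vb .
\]
Define
\[
b_0=1,\qquad b_{j+1}=-\tfrac12\mathcal C_\theta(\chi\,T_{N-j\ell}b_j),
\qquad a_j=z^{N-j\ell}b_j\quad(j\le2n).
\]
For $j\ge1$, $b_j$ has norm at most $C_Nd^2$ in $W^{s-2j,\infty}$ on the
same set, and $s-2j\ge n+3$. As $\theta\cdot\nabla z=0$, we have
$2\theta\cdot\nabla a_{j+1}=-(\Delta-V)a_j$ in $U^*$. Consequently
$v_0=e^{\tau z}\sum_{j=0}^{2n}\tau^{-j}a_j$ satisfies
\[
|(\Delta-V)v_0|=\tau^{-2n}e^{\tau\nu\cdot y}|(\Delta-V)a_{2n}|
\le C_Nd^2\tau^{-2n}|y|^ke^{\tau\nu\cdot y},
\]
where $k=N-(2n+1)\ell\ge s+n+2$. Lemma~\ref{solve} gives $w$ such that
$v=v_0+w$ solves \eqref{eqv} and, in $U$,
\[
|e^{-\tau z}\nabla_Aw|\le C_Nd^2\tau^{-3n/2+1}|y|^{k-n/2-2}
\le C_Nd^2\tau^{-n}|y|^s .
\]
This proves \eqref{expansion} with $c_j=\theta a_{j+1}+\nabla_Aa_j$, where
$a_{2n+1}=0$. The bounds on $c_j$ follow from those on $b_j$ and from
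$|A|\le C/|y|$. For \eqref{free}, note that $a_0=z^N$, that all other
terms carry a factor $d^2$, and that $|A-A_0|\le Cd|y|^{-2}$.
\end{proof}

\section{Proof of stability estimate}

Let $\gamma_1,\gamma_2\in\Gamma$, and let $\eps$ be any positive number
with $\eps\ge\|\Lambda_1-\Lambda_2\|_*$. Objects associated with
$\gamma_l$ carry the index $l$. Put
\[
m=\frac{\gamma_1-\gamma_2}{\sqrt{\gamma_1\gamma_2}},\qquad
g(y)=\begin{cases}|y|^s\,m(x(y)),&y\in U,\\ 0,&y\notin U.\end{cases}
\]
The function $g$ depends on $p$ and $d$. Alessandrini's identity takes
the following form, in which no power of $d$ is lost.

\begin{proposition}\label{ident}
If $v_l\in H^1(U)$ solves \eqref{eqv} with $V=V_l$, $l=1,2$, then
\[
\Bigl|\int_Ug\,|y|^{-s}\,\nabla_{A_1}v_1\cdot\nabla_{A_2}v_2\,dy\Bigr|
\le C\eps\,\|\nabla_{A_1}v_1\|_{L^2(U)}\|\nabla_{A_2}v_2\|_{L^2(U)} .
\]
\end{proposition}

\begin{proof}
The corresponding solutions $u_l$ of \eqref{eq} satisfy
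\begin{equation}\label{aless}
\int_\Omega(\gamma_1-\gamma_2)\nabla u_1\cdot\nabla u_2\,dx
=\langle(\Lambda_1-\Lambda_2)u_1,u_2\rangle .
\end{equation}
We may subtract constants from $u_l$. By the trace and Poincar\'e
inequalities, the right side is at most
$C\eps\|\nabla u_1\|_{L^2(\Omega)}\|\nabla u_2\|_{L^2(\Omega)}$. Changing
to the variable $y$ produces the factor $d^{n-2}$ on both sides.
\end{proof}

We now estimate the Fourier modes of $g$. Take an even function
$\chi_0\in C_0^\infty(B(0,2))$ equal to $1$ on $B(0,1)$, and let $S_j$ be
the Fourier multiplier with symbol $\chi_0(2^{-j}\xi)$. The next lemma is
the counterpart of the Fourier estimates in \cite[Section~3]{NUW13}.

\begin{lemma}\label{fourier}
If $j\ge2$ and $1/3\le|y_*|\le1/\kappa$, then
\begin{equation}\label{high}
|(S_j-S_{j-1})g(y_*)|\le C2^{-j}\|g\|_{L^\infty}+C\exp(C2^j)\,\eps .
\end{equation}
For every $j\ge1$ and $\delta>0$ there is a constant $C_{j,\delta}$ such
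that
\begin{equation}\label{low}
\|S_jg\|_{L^\infty}\le\delta\|g\|_{L^\infty}+C_{j,\delta}\,\eps .
\end{equation}
The constants are independent of $p$, $d$, $x_0$, $\gamma_1$, $\gamma_2$
and $\eps$.
\end{lemma}

\begin{proof}[Proof of \eqref{high}]
Take a finite smooth partition of unity $\{\chi_i\}$ on $S^{n-1}$,
subordinate to small caps with centres $\omega_i$. Choose a unit vector
$\nu_i\perp\omega_i$ with $y_*\in\mathrm{span}\{\omega_i,\nu_i\}$. For
$\omega$ in the $i$th cap, let $\nu=\nu(\omega)$ be the normalized
projection of $\nu_i$ onto $\omega^\perp$. If the caps are small, then
$(\nu\cdot y_*)^2+(\omega\cdot y_*)^2\ge|y_*|^2/2$.

For $\xi=2\tau\omega$ with $\tau\ge1$, apply Proposition~\ref{cgo} to
$\gamma_l$ with $N=N_0$ and
\[
\theta_1=\nu-i\omega,\qquad\theta_2=-\nu-i\omega .
\]
Then $\tau(\theta_1+\theta_2)=-i\xi$, $\theta_1\cdot\theta_2=-2$, and
$z_1z_2=-(\nu\cdot y)^2-(\omega\cdot y)^2$. By \eqref{expansion},
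\[
\tau^{-2}|y|^{-s}\,\nabla_{A_1}v_1\cdot\nabla_{A_2}v_2
=e^{-iy\cdot\xi}\bigl(\Sigma(y,\omega)+a(y,\xi)+O(|\xi|^{-n-1})\bigr)
\]
in $U$, where $\Sigma=-2(z_1z_2)^N|y|^{-s}$ and
$|\partial_\xi^\beta a|\le C|\xi|^{-1-|\beta|}$ for $|\beta|\le n+2$. The
function $\Sigma$ and its $\omega$-derivatives are Lipschitz in $y$ on
bounded sets, and $|\Sigma(y_*,\omega)|\ge1/C$. Proposition~\ref{ident}
gives
\[
\Bigl|\int_Ug(y)e^{-iy\cdot\xi}\bigl(\Sigma(y,\omega)+a(y,\xi)\bigr)dy\Bigr|
\le C|\xi|^{-n-1}\|g\|_{L^\infty}+Ce^{C|\xi|}\eps .
\]

Let $\psi_j$ be the symbol of $S_j-S_{j-1}$. It is supported in
$2^{j-1}\le|\xi|\le2^{j+1}$. Multiply the last integral by
$(2\pi)^{-n}e^{iy_*\cdot\xi}\psi_j(\xi)\chi_i(\omega)/\Sigma(y_*,\omega)$,
integrate in $\xi$, and sum over $i$. The result is
\[
\Bigl|(S_j-S_{j-1})g(y_*)+\int_U\mathcal K g\,dy\Bigr|
\le C2^{-j}\|g\|_{L^\infty}+C\exp(C2^j)\eps ,
\]
where
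\[
\mathcal K(y)=\sum_i\int e^{i(y_*-y)\cdot\xi}\psi_j(\xi)\chi_i(\omega)\,
\frac{\Sigma(y,\omega)-\Sigma(y_*,\omega)+a(y,\xi)}{\Sigma(y_*,\omega)}\,
\frac{d\xi}{(2\pi)^n}.
\]
Integrating by parts $n+2$ times, we get
\[
|\mathcal K(y)|\le C\bigl(|y-y_*|+2^{-j}\bigr)\,2^{jn}
\bigl(1+2^j|y-y_*|\bigr)^{-n-2}.
\]
Hence $\|\mathcal K\|_{L^1(U)}\le C2^{-j}$, and \eqref{high} follows.
\end{proof}

For \eqref{low} we use three known results.
\begin{enumerate}
\item[(a)] In a bounded Lipschitz domain, the DN map determines a positive
conductivity in $W^{2,\infty}$. See \cite{SU87,CR} for $n\ge3$ and
\cite{Na} for $n=2$.
\item[(b)] Let $B$ be a ball, $t>n/2$ an integer and $q\in H^t(B)$. If
$\zeta\in\mathbb C^n$, $\zeta\cdot\zeta=0$ and $|\zeta|$ is large, then
$\Delta v=qv$ has a solution $e^{\zeta\cdot x}(1+\psi)$ in $B$ with
$\|\psi\|_{H^t(B)}\le C/|\zeta|$ \cite{SU87,Ha}.
\item[(c)] Let $q\in C^2(\overline B)$ and $G\in C_0^2(B)$. If
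$\int Gv_1v_2=0$ for all solutions of $\Delta v_l=qv_l$ in $B$, then
$G=0$. This is the completeness of products shown in \cite{SU87} for
$n\ge3$ and in \cite{Bu} for $n=2$.
\end{enumerate}

\begin{proof}[Proof of \eqref{low}]
Suppose that \eqref{low} fails for some $j$ and $\delta$. Then there are
sequences of conductivities $\gamma_l^k$, points $p_k$, $x_0^k$ and
numbers $d_k$, $\eps_k$ such that
\[
\|S_jg_k\|_{L^\infty}>\delta\|g_k\|_{L^\infty}+k\eps_k .
\]
In particular $\eps_k/\|g_k\|_{L^\infty}\to0$ and $\eps_k\to0$. Passing to
a subsequence, we may assume that $x_0^k$ converges, that
$d_k\to d_\infty$, and that $g_k/\|g_k\|_{L^\infty}$ converges weak-$*$ to
a function $g_\infty$. All these functions vanish for $|y|>1/\kappa$, so
their images under $S_j$ converge uniformly. Thus $g_\infty\ne0$. We reach
a contradiction in each of two cases.

\medskip\noindent{\it Case 1: $d_\infty=0$.} Put $f=|y|^{-s}g_\infty$ and
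$\mathcal L\phi=\Delta\phi-2\dv(A_0\phi)$. Since $\dv A_0+|A_0|^2=0$,
harmonic functions $w_1,w_2$ satisfy
$2\nabla_{A_0}w_1\cdot\nabla_{A_0}w_2=\mathcal L(w_1w_2)$ for $y\ne0$.
Apply Proposition~\ref{cgo} with $\tau=1$, using $(\theta,N_1)$ for
$\gamma_1^k$ and $(\bar\theta,N_2)$ for $\gamma_2^k$. By \eqref{free} and
Proposition~\ref{ident}, we obtain in the limit
\begin{equation}\label{moments}
\int f\,\mathcal L\bigl(z^{N_1}\bar z^{N_2}e^{z+\bar z}\bigr)dy=0
\qquad(N_1,N_2\ge N_0,\ \theta\in\Theta).
\end{equation}
Let $\Pi\phi$ be the Taylor polynomial of $\phi$ at $0$ of degree $s+1$.
Then
\[
G(\phi)=\int f\,\mathcal L(\phi-\Pi\phi)\,dy
\]
defines a compactly supported distribution of order at most $s+2$. Let
$G_\theta$ be its push-forward to $\mathbb C$ under $y\mapsto z$. By
\eqref{moments}, $|z|^{2N_0}e^{z+\bar z}G_\theta$ annihilates all
polynomials in $z,\bar z$, and so it vanishes. Hence $G_\theta$ is
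supported at $z=0$, and $G\bigl((\nu\cdot y)^b\bigr)=0$ for all integers
$b>s+2$ and all unit vectors $\nu$. These powers span the homogeneous
polynomials of degree $b$. So the Fourier transform of $G$ is a
polynomial, and $G$ is supported at the origin. This means that
\[
\Delta f+2A_0\cdot\nabla f=0\quad\text{in }\R^n\setminus\{0\}.
\]
Therefore $f$ is real analytic in this connected set. It vanishes for
$|y|>1/\kappa$, so $g_\infty=0$, a contradiction.

\medskip\noindent{\it Case 2: $d_\infty>0$.} Now $|y|$ is bounded below on
the sets $U$. After passing to a subsequence, $m_k/\|g_k\|_{L^\infty}$
converges weak-$*$ in $L^\infty(\Omega)$ to a function $\mu$, and
$\mu\ne0$ because the inversions converge on $\overline\Omega$. We extend
$\mu$ by zero. We may also assume that $\gamma_1^k$ and $\gamma_2^k$
converge uniformly to elements of $\Gamma$. The limits have the same DN
map, so by (a) they are equal to a single $\gamma$.

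Let $u_1,u_2\in H^1(\Omega)$ solve \eqref{eq} for $\gamma$. The solutions
for $\gamma_l^k$ with the same boundary values converge to $u_l$ in
$H^1(\Omega)$. Dividing \eqref{aless} by $\|g_k\|_{L^\infty}$, we get in
the limit $\int\mu\gamma\nabla u_1\cdot\nabla u_2=0$. Take a ball
$B\supset\overline\Omega$. Since
$2\gamma\nabla u_1\cdot\nabla u_2=\dv(\gamma\nabla(u_1u_2))$, the
distribution
\[
G=\gamma^{-1}\dv(\gamma\nabla\mu)\in H^{-2}(\R^n),\qquad
\mathrm{supp}\,G\subset\overline\Omega,
\]
annihilates all products $v_1v_2$ of solutions of $\Delta v=qv$ in $B$.

Use (b) with $t=s-2$ and $\zeta_l=\tau\theta_l$ as in the proof of
\eqref{high}. For large $|\xi|$ we have
$v_1v_2=e^{-ix\cdot\xi}(1+\psi)$ with $\|\psi\|_{H^t(B)}\le C/|\xi|$, so
\[
|\widehat G(\xi)|^2\le\frac C{|\xi|^2}\|e^{-ix\cdot\xi}G\|_{H^{-t}}^2
\le\frac C{|\xi|^2}\int(1+|\xi-\eta|)^{-2t}|\widehat G(\eta)|^2d\eta .
\]
Multiplying by $(1+|\xi|)^{2b+2}$ and integrating shows that $G\in H^b$
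implies $G\in H^{b+1}$ whenever $|b|<t-n/2$. Starting from $b=-2$ and
using $t\ge5n+1$, we find $G\in C_0^2(B)$. By (c), $G=0$. Thus $\mu$ is a
compactly supported solution of $\dv(\gamma\nabla\mu)=0$ in $\R^n$. It
belongs to $H^1$ by elliptic regularity, and testing against $\mu$ gives
$\mu=0$, a contradiction.
\end{proof}

It remains to absorb the terms containing $\|g\|_{L^\infty}$.

\begin{proof}[Proof of Theorem~\ref{thm}]
Let $\mathcal N=\|\gamma_1-\gamma_2\|_{W^{s,\infty}(\Omega)}$. The
function $m|_\Omega$ has an extension with norm at most $C\mathcal N$ in
$W^{s,\infty}(\R^n)$. Fix $p\in\partial\Omega$ and $T\ge1$, and put
\[
E(d)=\sup\{|m(x)|:\ x\in\overline\Omega,\ |x-p|\le d\}.
\]
Let $0<d\le D$ and $h=d/T$. For $x\in\Omega$ we have $|x-p|\le Rd$ with
$R=(1+1/\kappa)/|y|\ge1$. Hence
\begin{equation}\label{gE}
\|g\|_{L^\infty}\le C\sup_{R\ge1}R^{-s}E(Rd).
\end{equation}

Let $x_*\in\overline\Omega$ with $|x_*-p|\le d$. By \eqref{cork},
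$\Omega\cap B(x_*,h)$ contains a ball of radius $\kappa h$. There is a
smooth function $\phi$ supported in this ball such that
$\|\phi\|_{L^1}+h\|\nabla\phi\|_{L^1}\le C$ and $\int\phi P=P(x_*)$ for
all polynomials $P$ of degree less than $s$. By Taylor's formula,
\[
|m(x_*)|\le\Bigl|\int m\phi\,dx\Bigr|+C\mathcal Nh^s .
\]
Changing variables, $\int m\phi\,dx=\int g\Phi\,dy$. Here $\Phi$ is
supported in $\{1/3\le|y|\le1/\kappa\}$, $\|\Phi\|_{L^1}\le C$, and
$\|\nabla\Phi\|_{L^1}\le CT$. For $1\le j_0\le J$ we split
\[
\int g\Phi=\int(S_{j_0}g)\Phi
+\sum_{j=j_0+1}^{J}\int\bigl((S_j-S_{j-1})g\bigr)\Phi
+\int g\,(\Phi-S_J\Phi).
\]
Given $\delta\in(0,1/2)$, take the least integers $j_0$ and $J$ with
$2^{-j_0}\le\delta$ and $2^{-J}T\le\delta$. We bound the first term by
\eqref{low} and the sum by \eqref{high}. For the last term we use
$\|\Phi-S_J\Phi\|_{L^1}\le C2^{-J}T$. Together with \eqref{gE}, this gives
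\begin{equation}\label{key}
E(d)\le C_0\delta\sup_{R\ge1}R^{-s}E(Rd)+C_0\mathcal N(d/T)^s
+C_1e^{C_1T}\eps ,
\end{equation}
where $C_0>1$ is independent of $\delta$, and $C_1$ depends on $\delta$.

Fix $\delta=1/(2C_0)$, and define
\[
W(d)=C_0\mathcal N(d/T)^s+C_1e^{C_1T}\eps,\qquad
\mathcal M=\sup_{0<d\le D}E(d)/W(d).
\]
The number $\mathcal M$ is finite because $\eps>0$. Since $E$ is constant
for $d\ge D$, we have
$E(Rd)\le\mathcal MW(Rd)\le\mathcal MR^sW(d)$ for all $R\ge1$. So
\eqref{key} implies $\mathcal M\le\mathcal M/2+1$, that is,
\[
E(d)\le2C_0\mathcal N(d/T)^s+2C_1e^{C_1T}\eps\qquad(0<d\le D,\ T\ge1).
\]

Now let $x\in\overline\Omega$ and $0<h\le D$. Take for $p$ a boundary
point nearest to $x$, and put $d=\max\{d(x),h\}$ and
$T=d/h\le1+d(x)/h$. Letting $\eps$ decrease to
$\|\Lambda_1-\Lambda_2\|_*$, we obtain \eqref{main}. For $h>D$,
\eqref{main} follows from $|\gamma_1-\gamma_2|\le\mathcal N$.
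\end{proof}

\section{Optimality of the estimate}

This section contains the proof of Theorem~\ref{thm2}. As in \cite{Ma},
the lower bound rests on the decay of high spherical harmonics. We replace
the counting argument of \cite{Ma} by the Borsuk--Ulam theorem, as is
usual in the theory of widths \cite{DHM}. This gives the exact exponent
with real conductivities.

\begin{proof}[Proof of Theorem~\ref{thm2}]
Write $d=d(x)$ and $L=\log(2+d^s/\eps)$. If $d=0$, the upper bound follows
by letting $h\to0$ in \eqref{main}. If $d>0$, take $h=2Cd/L$ with $C$ as
in \eqref{main}. The first term in \eqref{main} is then at most
$C\eps(2+d^s/\eps)^{1/2}$. This is $O(\eps)$ if $d^s\le\eps$, and
$O((d/L)^s)$ otherwise. The second term is $O((d/L)^s)$.

The constant conductivities $1$ and $1+\eps/C$, with $C$ large, show that
$\mathcal E(x,\eps)\ge\eps/C$. It remains to prove that
$\mathcal E(x,\eps)\ge(d/L)^s/C$ for $d>0$.

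Let $N\ge1$ be an integer, $\rho=d/2$ and $h=\rho/(4N+4)$. Take
$\phi\in C_0^\infty(0,1)$ with $0\le\phi\le1=\phi(1/2)$. For
$t\in\R^{N+1}$ with $\max_i|t_i|=1$, put
\[
\gamma_t(x')=1+c_0h^s\sum_{i=0}^Nt_i\,
\phi\Bigl(\frac{|x'|-\rho/4}{h}-i\Bigr).
\]
Then $\gamma_t=1$ outside $B(0,\rho/2)$. For small $c_0=c_0(n,s,D)>0$ we
have $\|\gamma_t-1\|_{W^{s,\infty}}\le1/2$. The DN map $\Lambda_t^B$ of
$\gamma_t$ on $B=B(0,\rho)$ acts on spherical harmonics of degree $l$ as
multiplication by a real number $\mu_l(t)$. This number is continuous in
$t$, and $\mu_0(t)=0$. By the Borsuk--Ulam theorem there is $t$ such that
\[
\mu_l(t)=\mu_l(-t)\qquad(0\le l\le N).
\]

Let $u_0$ be a real homogeneous harmonic polynomial of degree $l>N$, and
let $u$ be the solution for $\gamma_{\pm t}$ in $B$ with the same boundary
values. The energy estimate gives
$\|\nabla(u-u_0)\|_{L^2(B)}\le2\|(\gamma_{\pm t}-1)\nabla u_0\|_{L^2(B)}$.
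Hence
\[
\Bigl|\int_B(\gamma_{\pm t}-1)\nabla u\cdot\nabla u_0\Bigr|
\le Ch^s\|\nabla u_0\|^2_{L^2(B(0,\rho/2))}
\le Ch^s4^{-l}\|\nabla u_0\|_{L^2(B)}^2 .
\]
By \eqref{aless} on $B$, the left side compares $\Lambda^B_{\pm t}$ with
the DN map of the conductivity $1$ on the trace of $u_0$. Expand in
spherical harmonics, and recall that harmonic extension minimizes the
Dirichlet integral. We obtain
\begin{equation}\label{ball}
|\langle(\Lambda^B_t-\Lambda^B_{-t})w_1,w_2\rangle|
\le Ch^s4^{-N}\|\nabla w_1\|_{L^2(B)}\|\nabla w_2\|_{L^2(B)}
\end{equation}
for all $w_1,w_2\in H^1(B)$.

Since some $|t_i|$ equals $1$, there is a point of $B(0,\rho/2)$ at which
$|\gamma_t-\gamma_{-t}|=2c_0h^s$. Translate the construction so that this
point is $x$. The ball $B$ then lies in $B(x,3d/4)\subset\Omega$, and the
translates $\gamma_1,\gamma_2$ of $\gamma_t,\gamma_{-t}$ belong to
$\Gamma$. They agree outside $B$. Applying \eqref{aless} first on $\Omega$
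and then on $B$, and using \eqref{ball}, we get
\[
\|\Lambda_1-\Lambda_2\|_*\le Cd^s4^{-N}.
\]
We can choose $N$ with $N+1\le CL$ so that the right side is at most
$\eps$. Then $\mathcal E(x,\eps)\ge2c_0h^s\ge(d/L)^s/C$.
\end{proof}

\end{document}
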